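\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title{Wall-crossing and the resummation of curve-counting invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newenvironment{pf}{\paragraph{Proof}}{\qed\par\medskip}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\St}{\mathsf S}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\PT}{\operatorname{PT}}

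\begin{document}

\begin{abstract}
We study the stable pair partition function of a Calabi-Yau threefold of Picard rank one as a series in the degree variable. We prove that its $q$-Borel transform is meromorphic on the whole plane, and that the series has a unique resummation, to all instanton orders, whose Stokes jumps are given by the Donaldson-Thomas invariants of two-dimensional sheaves.
\end{abstract}
\maketitle

\section{Introduction}

The stable pair invariants of a Calabi-Yau threefold in a fixed degree sum to a rational function, as Bridgeland proved by wall-crossing with one-dimensional sheaves \cite{Br1}. This paper concerns the remaining sum, over the degree, which diverges already for the quintic. We show that its divergence is governed by wall-crossing with two-dimensional sheaves, and we use this to resum it.

Let $M$ be a smooth complex projective threefold with trivial canonical bundle and $\operatorname{Pic}(M)=\Z H$, with $H$ ample. Set $\kappa=H^3$ and $\chi_r=\chi(\OO_M(rH))$. Let $\PT(d,n)$ be the stable pair invariant \cite{PT} of degree $d$ and Euler characteristic $n$, and put
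\[Z_d(q)=\sum_{n}\PT(d,n)(-q)^n,\qquad Z=\sum_{d\geq0}Z_d(q)\,x^d.\]
We take $0<|q|<1$, and choose $\log q$ to define fractional powers. A complete intersection curve of degree $d$ in a member of $|H|$ has genus $1+\gamma(d)$, where
\[\gamma(d)=d(d+\kappa)/2\kappa.\]
This suggests forming the $q$-Borel transform
\[B(\xi)=\sum_{d\geq 0}(-1)^d q^{\gamma(d)}Z_d(q)\,\xi^d.\]

Write $v(d,n)$ for the numerical class of an ideal sheaf $I_C$ with $\deg C=d$ and $\chi(\OO_C)=n$. Every two-dimensional sheaf has a class of the form
\[\alpha(r,k,m)=v(k,m)-[\OO_M(-rH)],\qquad r\geq1,\quad k,m\in\Z.\]
Let $\Omega(r,k,m)$ be the Donaldson-Thomas (DT) invariant \cite{JS} of Gieseker semistable sheaves in this class. The series
\[h_k(q)=q^{\gamma(k)}\sum_m\Omega(1,k,m)\,q^m\]
depends only on $k$ modulo $\kappa$, so we can write $h_k=\sum_{\zeta^\kappa=1}\zeta^k\,\hat h_\zeta$.

\begin{thm}\label{borel}
Let $M$ be as above and suppose $0<|q|<1$.
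\begin{itemize}
\item[(a)] For all $r$ and $k$ the Laurent series $\sum_m\Omega(r,k,m)q^m$ converges.
\item[(b)] The series $B(\xi)$ converges for $|\xi|<1$ and extends to a meromorphic function on $\C$. Its poles have order at most three and lie among the points where $\zeta q^{e/\kappa}\xi=1$, with $\zeta^\kappa=1$ and $e\in\Z_{\geq0}$. At such a point
\[\lim\,(1-\zeta q^{e/\kappa}\xi)^3B(\xi)=\frac{(-1)^{\chi_1-1}}{\kappa}\,\hat h_\zeta(q)\,(-\zeta)^{-e}q^{-\gamma(e)}Z_e(q).\]
\end{itemize}
\end{thm}

Thus $Z$ is resurgent: its coefficients reappear at the singularities of its own Borel transform. On the quintic $h_0=5-800q+58500q^2+\cdots$ is nonzero \cite{AFKPS}, so the poles of $B$ determine every $Z_e$.

Surfaces of all degrees enter when one tries to sum $Z$. Define $q$-difference operators on holomorphic functions on $\C^*$ by
\[\Delta_{r,k}f=(-1)^{\chi_r+rk-1}\sum_m\Omega(r,k,m)\,q^mx^k\,(\chi_r-m-rk-rx\partial_x)\,f(q^{-r}x).\]
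Given $T'\leq T$ and an integer $\rho\geq1$, the Stokes operator is the finite sum
\[\St^\rho_{T,T'}=\sum\frac{1}{|\operatorname{Aut}(\mu)|}\,\Delta_{r_1,k_1}\cdots\Delta_{r_p,k_p},\qquad \mu_j=\frac{k_j}{r_j\kappa}+\frac{r_j}2+\sum_{i<j}r_i.\]
It runs over sequences with $\sum r_j=\rho$ and $T\geq\mu_1\geq\dots\geq\mu_p>T'$, and $\operatorname{Aut}(\mu)$ is the group of permutations fixing $(\mu_1,\dots,\mu_p)$.

By a \emph{family} we mean a collection of holomorphic functions $f_T$ on $\C^*$ indexed by large real numbers $T$. Estimates for families are taken as $T\to\infty$, on each annulus
\begin{equation}\label{annulus}|q|^{T+b}\leq|x|\leq|q|^{T-b},\end{equation}
with constants depending on $b$. A family has \emph{order} $a$ if it is $O(|q|^{aT^2-CT})$, and is \emph{negligible} if it has order $a$ for every $a$. The operator $\St^\rho_{T,T-1}$ raises the order by $\rho\kappa/2$. In the language of physics this is the instanton weight of a D4-brane of class $\rho H$.

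\begin{thm}\label{sum}
For each $0<|q|<1$ there is a family $(f_T)$ such that
\begin{itemize}
\item[(a)] for every $N$ one has $f_T=\sum_{d<N}Z_d(q)x^d+O(|q|^{NT})$,
\item[(b)] for every $N$, uniformly in $T-1\leq T'\leq T$, the expression
\[f_T-f_{T'}-\sum_{\rho=1}^N\St^\rho_{T,T'}f_{T'-\rho}\]
has order $(N+1)\kappa/2$.
\end{itemize}
Any two such families differ by a negligible one.
\end{thm}

Condition (a) alone says nothing about terms smaller than all powers of $x$. Condition (b) is a Riemann-Hilbert problem which fixes them to every instanton order. The solution is a generating function for rank one DT invariants at a stability condition of finite volume $T$.

The idea that DT invariants are the Stokes data of curve-counting series comes from \cite{Br2} and from numerical work on the genus expansion such as \cite{GKKM}. Our results realise it for compact threefolds, in the degree variable. The analytic framework is modelled on the $q$-Gevrey asymptotics of Ramis and Zhang \cite{Zh}.

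The wall-crossing we use is not new. Relations between ranks zero and one were found by Denef and Moore \cite{DM}, Toda \cite{To}, and Feyzbakhsh and Thomas \cite{FT}. The closest earlier result is Feyzbakhsh's formula \cite[Theorem 1]{AFKPS}, a coefficientwise version of \eqref{oneline} below; see also \cite{LR}. These are formal identities. To draw analytic conclusions we need to know that the invariants grow slowly, and proving this (Theorem \ref{growth}) is our main task. A crude bound on Gromov-Witten invariants controls many derivatives at $q=1$, while wall-crossing controls the extreme coefficients in terms of smaller invariants. We combine the two by an induction on ranks zero and one together. The conjectural modularity of the series $h_k$ is not used.

Theorem \ref{sum} falls short of an exact non-perturbative partition function, since negligible terms remain undetermined. Controlling them is tied to the growth of $Z_d$ on the unit circle. There black hole entropy predicts $\exp(cd^{3/2})$, as tested numerically in \cite{AKP}, whereas our bound is only $\exp(o(d^2))$. We also say nothing about higher Picard rank.

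\smallskip
\noindent{\bf Notation} The letter $C$ denotes a positive constant which may change from line to line. In Sections 2 to 5 it depends only on $M$ unless we say otherwise. We record a class by $(\ch_0,H^2\ch_1/\kappa,H\ch_2,\ch_3)$, so that $v(d,n)=(1,0,-d,-n)$. The invariant of a class containing no sheaves is zero.

\section{Preliminaries}

This section collects the results we take from the literature.

\subsection{Gromov-Witten invariants}
Let $N_{g,d}$ be the connected Gromov-Witten invariants of $M$. Pardon \cite{Pa} proved that $\log Z=\sum N_{g,d}\lambda^{2g-2}x^d$ under $q=\exp(i\lambda)$. The Gopakumar-Vafa invariants $n_{g,d}$ vanish for $g\gg0$ in each degree \cite{DIW}, so there is an identity of rational functions in each degree
\[\log Z=\sum_{d,k\geq1}\sum_{g\geq0}\frac{n_{g,d}}k\,(2-q^k-q^{-k})^{g-1}x^{kd}.\]
Separating the terms with $g=0$ gives a factorization
\begin{equation}\label{factor}Z=Z^0\cdot L,\qquad L=\sum_{d\geq0}L_d(q)x^d.\end{equation}
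Each $L_d=\sum L_{d,n}q^n$ is a Laurent polynomial with $L_{d,n}=L_{d,-n}$. We set $\|L_d\|=\max_n|L_{d,n}|$.

\subsection{Tilt stability}
For real $b$ and $t>0$ put $\ch^b=\exp(-bH)\ch$. Tilt stability is defined on the tilt of $\operatorname{Coh}(M)$ at slope $b$ by the function
\[\nu_{b,t}=\big(H\ch_2^b-\tfrac12t^2\kappa\ch_0\big)/H^2\ch_1^b.\]
We use the following facts from \cite{BMS}. Harder-Narasimhan filtrations exist. The walls for a given class form a locally finite set of nested semicircles, with tops on the curve $\nu_{b,t}=0$. For $t\gg0$ the semistable objects of finite slope and rank $0$ or $1$ are the pure slope-semistable sheaves. Semistable objects satisfy $(H^2\ch_1)^2\geq2\kappa\ch_0H\ch_2$.

For a semistable object with $\nu_{b,t}=0$ one therefore has
\begin{equation}\label{bog}H^2\ch_1^b\geq t\kappa\,|\ch_0|.\end{equation}
By a theorem of Li, Liu, Perry and Zhao \cite[Theorem 1.1]{LLPZ} such an object also satisfies
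\begin{equation}\label{bmt}\ch_3^b\leq(t^2/6+C)\,H^2\ch_1^b.\end{equation}

\subsection{Two-dimensional sheaves}
For $\alpha=\alpha(r,k,m)$ we have $\ch_3=r^3\kappa/6-m$, and we define
\[e=-H\ch_2=k+r^2\kappa/2,\qquad \mu=e/r\kappa,\qquad w=e^2-2r\kappa\ch_3.\]
Tensoring with $\OO(-H)$ increases $\mu$ by $1$ and preserves $r$, $w$ and $\Omega(\alpha)$. The slope $\nu_{b,t}(\alpha)$ vanishes on the line $b=-\mu$, and by \eqref{bog} no wall meets this line at a height $t>r/2$. So above this height the semistable objects are the slope-semistable sheaves. Since $\ch_3^{-\mu}=-w/2r\kappa$, inequality \eqref{bmt} gives a constant $C_0$ such that all these sheaves satisfy
\begin{equation}\label{what}\hat w:=w+C_0r^4\geq0.\end{equation}
Finally, $v(d,n)=\alpha(r,k,m)+v(d',n')\otimes\OO(-rH)$ holds precisely when
\begin{equation}\label{add}d=k+d',\qquad n=m+n'-rd',\end{equation}
and then Riemann-Roch gives $\chi(v(d,n),\alpha)=\chi_r-m-rd$.

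\section{Wall-crossing}

Here we define rank one invariants at finite volume and compare them with stable pair invariants. The arguments follow \cite{FT,MS}.

\subsection{Walls in rank one}
Let $v=v(d,n)\otimes\OO(-\rho H)$ with $d\geq0$. We say that $(v,T)$ is \emph{in range} if $T>\rho$ and
\[t:=\sqrt{(T-\rho)^2-2d/\kappa}\ \geq\ 2\sqrt{d+1}.\]
Then $\nu_{-T,t}(v)=0$, and we call the $\nu_{-T,t}$-semistable objects of class $v$ \emph{$T$-semistable}. By twisting we can usually assume $\rho=0$. In that case $2\sqrt d\leq T$ and $T^2\leq3t^2/2$.

\begin{lemma}\label{walls}
Suppose that a $T$-semistable object of class $v(d,n)$ is filtered by semistable objects with $\nu_{-T,t}=0$. Then one factor has rank one and is in range. The others are slope-semistable two-dimensional sheaves with $\mu=T$. If $T>d/\kappa+1$, the $T$-semistable objects are the ideal sheaves.
\end{lemma}

\begin{pf}
The numbers $H^2\ch_1^{-T}$ of the factors sum to $\kappa T<3\kappa t$. By \eqref{bog} one factor has rank one and the rest have rank zero. If the latter have total first Chern class $rH$, then $r\leq T-t<t$, so they are sheaves as claimed. The rank one factor has the same $t$, and degree
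\begin{equation}\label{drop}0\leq d'=d-r\kappa(T-r/2).\end{equation}
If $T>d/\kappa+1$ this forces $r=0$, so there are no walls.
\end{pf}

\begin{lemma}\label{genus}
A $T$-semistable object of class $v(d,n)$ satisfies
\[-n\leq dT/2+C_1(d^{3/2}+1)\]
for a constant $C_1$ depending only on $M$.
\end{lemma}

\begin{pf}
We use induction on $d$. If the object stays semistable until $t=2\sqrt{d+1}$, then \eqref{bmt} gives the result. Otherwise it has a filtration as in Lemma \ref{walls} at some $T'\leq T$, with $r\geq1$. By \eqref{what}, \eqref{add} and induction,
\[-n\leq dT'/2+C_1(d'^{3/2}+1)+C(rd+r^2T'+r^3).\]
By \eqref{drop} we have $d-d'\geq rT'/2$, and so $r\leq\sqrt d\leq T'$. The last term is thus at most $C\sqrt d\,(d-d')\leq C(d^{3/2}-d'^{3/2})$, and the induction closes if $C_1$ is large.
\end{pf}

\subsection{The Hall algebra identity}
For a function $P$ on classes in range define
\[(\partial_TP)(v)=\sum_{\mu(\alpha)=T}(-1)^{\chi(v,\alpha)-1}\chi(v,\alpha)\,\Omega(\alpha)\,P(v-\alpha),\]
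the sum being over those $\alpha$ for which $(v-\alpha,T)$ is in range.

\begin{prop}\label{wc}
There are numbers $P_T(v)$, defined for $(v,T)$ in range, such that
\begin{itemize}
\item[(a)] $P_T(v\otimes\OO(-H))=P_{T-1}(v)$, and $P_T(v(d,n))=\PT(d,n)$ for $T>d/\kappa+1$,
\item[(b)] $P_T(v(d,n))=0$ unless $-n\leq dT/2+C_1(d^{3/2}+1)$,
\item[(c)] $P_T(v)$ is a right-continuous step function of $T$, and $P_T=\exp(\partial_T)P_{T-0}$.
\end{itemize}
\end{prop}

\begin{pf}
Let $\mathcal F$ be the category of slope-semistable two-dimensional sheaves with $\mu=T$. Let $1_+$ and $1_-$ be the characteristic functions of the rank one objects semistable just above and just below $T$. By Lemma \ref{walls}, a $T$-semistable object is uniquely an extension of an object of $1_+$ by an object of $\mathcal F$, and uniquely an extension of an object of $\mathcal F$ by an object of $1_-$. Conversely all such extensions are $T$-semistable.

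By \eqref{what} and Lemma \ref{genus} each class has finitely many such decompositions. Induction on $d$, and downwards on $T$, shows that all these objects are sheaves and form constructible sets. So in each class there is an identity in the motivic Hall algebra of $\operatorname{Coh}(M)$
\[1_{\mathcal F}*1_+=1_-*1_{\mathcal F}.\]

Gieseker Harder-Narasimhan filtrations write $1_{\mathcal F}$ as an ordered product of elements $\exp(\epsilon)$, one for each reduced Hilbert polynomial. Each $\epsilon$ lies in Joyce's Lie algebra of virtual indecomposables, as does the characteristic function of ideal sheaves. By conjugation, so do all the $1_\pm$. The Joyce-Song map \cite[Theorem 5.14]{JS} is a homomorphism from this Lie algebra to the one with bracket $[c_u,c_v]=(-1)^{\chi(u,v)}\chi(u,v)c_{u+v}$, and takes $\epsilon_\alpha$ to $-\Omega(\alpha)c_\alpha$. Let $-J_T(v)$ be the coefficients of the image of $1_+$. As $\chi$ vanishes on pairs of classes in $\mathcal F$, we obtain $J_T=\exp(\partial_T)J_{T-0}$.

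Define $P_T$ by dividing $\sum_nJ_T(v(d,n))q^n$ by the degree zero DT series, and extend to twisted classes by the first equation in (a). The division preserves the vanishing given by Lemma \ref{genus}. It commutes with $\partial_T$ because $\chi(\OO_{\mathrm{pt}},\alpha)=0$. The rest of (a) is the DT/PT correspondence \cite[Theorem 1.1]{Br1}.
\end{pf}

In particular $Z_d$ and $L_d$ have poles of order at most $Cd^2$ at $q=0$.

\begin{cor}\label{expand}
Let $v=v(d,n)$, with $(v,T)$ in range. Then
\[P_T(v)=\PT(d,n)+\sum c\,\Omega(\alpha_1)\cdots\Omega(\alpha_p)\PT(d_p,n_p).\]
The sum is over certain sequences with $p\geq1$ and $T<\mu_1\leq\dots\leq\mu_p$, and
\[v_j=v-\alpha_1-\dots-\alpha_j=v(d_j,n_j)\otimes\OO(-\rho_jH).\]
In each term $d_j\geq0$, $\rho_p\leq2d/\kappa T$, and $|c|\leq\prod|\chi(v_j,\alpha_j)|$, with equality if $p=1$. Moreover
\begin{equation}\label{adm}-n_j\leq d_j\mu_j/2+C_1(d^{3/2}+1)\quad\text{whenever $j=p$ or $\mu_j<\mu_{j+1}$}.\end{equation}
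All sequences with $p=1$ and $(v_1,\mu_1)$ in range which satisfy \eqref{adm} occur.
\end{cor}

\begin{pf}
Iterate the identity
\[P_T(v)=\PT(d,n)+\sum_{\mu>T}\big((\exp(-\partial_\mu)-1)P_\mu\big)(v),\]
discarding at each stage the terms which vanish by Proposition \ref{wc}(b). The parameter $t$ never decreases in this process, so $d_{j-1}-d_j\geq r_j\kappa T/2$ by \eqref{drop}.
\end{pf}

\section{A bound for Gromov-Witten invariants}

Wall-crossing cannot by itself limit the size of the invariants. The geometric input is the following estimate.

\begin{prop}\label{gw}
For $g\geq0$ and $d\geq1$ one has $|N_{g,d}|\leq n^{Cn}$, where $n=g+d+1$.
\end{prop}

In genus zero a factorial bound is due to McLean \cite{Mc}, who also works with the degree of a normal cone. Our chart is modelled on the spaces of principal parts in \cite{ELSV}. The notation of this section is not used elsewhere.

\subsection{The virtual class}
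Embed $M\subset\PP^N$ so that $\OO(1)|_M$ is the cube of a very ample bundle. Fix $k\geq2$ such that $M$ is cut out by forms of degree $k$ and $T_M(k)$ is globally generated. Let $\M$ be the stack of stable maps, with universal curve $\pi$ and universal map $f$. The bundle $\LL=f^*\OO(1)$ has fibre degree $e=O(n)$. Choose an exact sequence $0\to K\to\OO(-k)^{\oplus a}\to T_M\to0$. It gives a resolution
\[R\pi_*f^*T_M=[E_0\to E_1],\qquad E_0=R^1\pi_*f^*K,\quad E_1=(R^1\pi_*\LL^{-k})^{\oplus a},\]
by bundles of rank $O(n)$. The intrinsic normal cone relative to the stack of prestable curves defines a cycle $\sum m_i[C_i]$ in $E_1$, and $N_{g,d}=\sum m_i\deg0^![C_i]$ \cite{BF}.

By \cite[Section 4.3]{FP} the bundles $\pi_*(\omega\otimes\LL)^j$ are nef for $j\geq2$. Hence $\omega\otimes\LL$ and $\B=\omega\otimes\LL^2$ are nef, as is the divisor class $\Lambda=\pi_*(\B^2)$. We write $E\langle\Lambda\rangle$ for the formal twist of a bundle by a divisor class.

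\begin{lemma}\label{nef}
There is a constant $c$, depending only on $M$, such that $E_0\langle c\Lambda\rangle$ and $E_1\langle c\Lambda\rangle$ are nef. The degree of $E_1$ on any curve is at most zero.
\end{lemma}

\begin{pf}
Both bundles are quotients of sums of copies of $R^1\pi_*\LL^{-c}$, for a fixed $c\geq1$. A line bundle quotient $Q$ on a curve therefore gives, by duality, a nonzero section of $\omega\otimes\LL^c\otimes\pi^*Q$. Restrict it to a component of the total space on which it is nonzero, and intersect with $\B$. Since $c\B-(\omega+c\LL)$ is nef, we get $\deg Q\geq-c\deg\Lambda$. By Riemann-Roch, $\deg\pi_*(\omega\otimes\LL^k)$ is the degree of the Hodge bundle plus $\frac12k\LL\cdot(\omega+k\LL)$, which is non-negative.
\end{pf}

\subsection{A chart}
Choose a general hyperplane $z_0=0$, and let $M_0\subset M$ be its section. Let $U$ be the stack of stable maps transverse to $M_0$, with an ordering of the divisor $\Sigma=f^{-1}(M_0)$. It is \'etale over $\M$, and its image meets the support of every $C_i$. A point of $U$ is a stable $e$-pointed curve together with $u\in H^0(\OO(\Sigma))^N$.

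Let $\bar\pi$ be the universal curve over $\overline{\M}_{g,e}$. There is a connecting homomorphism $\partial\colon J\to V$ between the vector bundles
\[J=\bar\pi_*\big(\OO(\Sigma)|_{(k+1)\Sigma}\big)^{\oplus N},\qquad V=R^1\bar\pi_*\OO(-k\Sigma)^{\oplus N}.\]
Its kernel, after any base change, is $H^0(\OO(\Sigma))^N$. Let $A\subset J$ consist of the jets $u$ for which $(z_0:u)$ maps $(k+1)\Sigma$ to $M$. Since $M_0$ is smooth, $A$ is smooth over $\overline{\M}_{g,e}$, and $\dim A=O(n)$.

The zero scheme of $\partial$ on $A$ is $U$, because an equation of $M$ which vanishes on $(k+1)\Sigma$ lies in $H^0(\OO(-\Sigma))=0$. It is nowhere dense, as $\partial$ is injective on the highest order terms of jets. Each $C_i$ thus corresponds to at least one component $C_i'$ of the normal cone $C_{U/A}$, with the same multiplicity $m_i$.

The bundle $T_M(-\log M_0)$ is the kernel of $\OO(1)^{\oplus N}\to N_{M/\PP^N}$. The normal bundle is a subbundle of a sum of copies of $\OO(k)$, so on all of $\M$ there is an inclusion of vector bundles
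\[\mathcal E=R^1\pi_*\big(f^*T_M(-\log M_0)\otimes\LL^{-k-1}\big)\ \subset\ \V=(R^1\pi_*\LL^{-k})^{\oplus N}.\]
Over $U$ we have $\V=V$. Multiplication by $z_0^{k+1}$ gives a map
\begin{equation}\label{obs}\mathcal E\longrightarrow R^1\pi_*f^*T_M=\operatorname{coker}(E_0\to E_1).\end{equation}
A point of $C_i'\subset V$ is the leading coefficient of $\partial$ along an arc in $A$ starting in $U$. This is the \v Cech obstruction to extending a map to $M$ with prescribed jets along $\Sigma$. It therefore lies in $\mathcal E$, and \eqref{obs} takes it to the usual obstruction to extending the map. By \cite[Section 4]{BF}, the vectors of $E_1$ whose classes arise from $C_i'$ in this way are dense in $C_i$.

\subsection{The degree of the cone}
We need a form of B\'ezout's theorem.

\begin{lemma}\label{bezout}
Let $\theta$ be a nef class on a proper Deligne-Mumford stack of pure dimension $p+1$. Let $X$ be the zero scheme of a section of a bundle $F$, with $F^\vee\langle\theta\rangle$ nef, and assume that $X$ is nowhere dense. Let $\D$ be the exceptional divisor of the blow-up of $X$. Then $\theta-\D$ is nef and $\D\cdot(\theta-\D)^p\leq\theta^{p+1}$. The components of $X$ of any given dimension have total $\theta$-degree at most $\theta^{p+1}$.
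\end{lemma}

\begin{pf}
The bundle $\OO(-\D)$ is a quotient of $F^\vee$, so $\theta'=\theta-\D$ is nef. Hence $\D\,\theta'^i\theta^{p-i}=\theta'^i\theta^{p+1-i}-\theta'^{i+1}\theta^{p-i}$ lies between $0$ and $\theta^{p+1}$. A component of codimension $i+1$ contributes at least its degree to this number.
\end{pf}

Compactify $J$ to $\bar J=\PP(J\oplus\OO)$, with hyperplane class $\eta$. Recall that $\psi=\sum\psi_i$, the Arbarello-Cornalba class $\kappa_1$ and the Hodge bundle are nef on $\overline{\M}_{g,e}$. The bundle $J$ is filtered by line bundles of classes $j\psi_i$ with $-1\leq j<k$. Similarly $V^\vee$ is filtered by copies of the Hodge bundle and line bundles of classes $-j\psi_i$ with $0\leq j<k$. So $\eta+k\psi$ and $V^\vee\langle k\psi\rangle$ are nef. Set $\theta=\eta+k\psi+\kappa_1$.

The top self-intersection of $\theta$ is a combination of integrals of monomials in $\psi_i$ and $\kappa_1$, with coefficients of total size at most $n^{Cn}$. Replacing each $\kappa_1$ by an extra marked point carrying $\psi^2$ does not decrease such an integral. Aggarwal's bound \cite[Proposition 1.2]{Ag}
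\[\int_{\overline{\M}_{g,l}}\psi_1^{a_1}\cdots\psi_l^{a_l}\leq(3/2)^{l-1}\frac{(6g+2l-5)!!}{24^gg!\prod(2a_i+1)!!}\]
then gives $\theta^{\dim\bar J}\leq n^{Cn}$.

The equations of $A$ are sections of $\bar\pi_*(\OO(k\Sigma)|_{(k+1)\Sigma})\otimes\OO(k\eta)$, and the dual of the first factor is nef. Lemma \ref{bezout} applied to $k\theta$ shows that the closure $\bar A$ has degree at most $n^{Cn}$. Now blow up $\bar A$ along the zero scheme of the section $\partial$ of $V(\eta)$. Let $\D$ be the exceptional divisor, $p$ its dimension, and $\D_i$ the closure of $\PP(C_i')$. Put $\Theta=2\theta-\D$. By the same lemma $\Theta-\theta$ is nef, and
\begin{equation}\label{conedeg}\sum m_i\,\Theta^p\cdot\D_i\leq n^{Cn}.\end{equation}

\subsection{Proof of Proposition \ref{gw}}
Fix $i$. Choose a smooth projective variety $Y$, generically finite of degree $\nu$ over $\D_i$, with the following properties. The rational map $Y\to\M$ is a morphism. The tautological line extends to a subbundle $\ell\subset\mathcal E$. The preimage in $E_1$ of its image under \eqref{obs} extends to a subbundle $\W\subset E_1$. Put $\Q=E_1/\W$.

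The total space of $\W$ maps properly onto $C_i$, with general fibre of dimension $j=p-\operatorname{rk}\Q$. This fibre is generically a cover of degree $\nu$ of a subscheme of finitely many fibres of $\PP(V)\to U$, on which $\Theta$ is the hyperplane class. Its $\Theta$-degree is therefore at least $\nu$, and so
\[\nu\,|\deg0^![C_i]|\leq\big|\Theta^jc_{p-j}(\Q)\big|\leq\Xi^p,\qquad\Xi=\Theta+c\Lambda+c_1(\Q\langle c\Lambda\rangle).\]
The second inequality holds because the Chern classes of a nef bundle satisfy $0\leq c_l\leq c_1^l$ against products of nef classes \cite[Section 8.3]{La}.

We claim that $\deg\Xi\leq n^C\deg\Theta$ on every curve meeting the dense open set of $Y$ on which the above constructions were first defined. Products of $p-1$ nef classes are limits of positive multiples of such curves, so the claim gives $\Xi^p\leq n^{Cp}\Theta^p$. With \eqref{conedeg} this proves the Proposition.

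Over such a curve we have a family of stable maps $\CC$ and a family of stable pointed curves $\bar\CC$. After base change both are contractions of a family $\tilde\CC$ of pointed stable maps. As $\partial u=0$, the homogeneous coordinates of $f$ extend to sections of $\bar\LL=\OO(\Sigma+\bar\pi^*\eta)$ on $\bar\CC$. Hence there is a map $\LL\to\bar\LL$ on $\tilde\CC$ which is an isomorphism on the generic fibre. Intersecting with the nef class $\A=\omega_{\bar\pi}(\Sigma)$, and using $\A\cdot\Sigma=0$, we find
\[\B\cdot\A\leq(\omega_{\bar\pi}+2\bar\LL)\cdot\A=\deg\kappa_1+2(2g-2+e)\deg\eta\leq Cn\deg\Theta.\]
On each component of $\tilde\CC$, with fibre class $F$, the Hodge index theorem gives $(\B^2)(\A\cdot F)\leq2(\B\cdot\A)(\B\cdot F)$. Thus $\deg\Lambda\leq Cn^2\deg\Theta$.

The map $\LL\to\bar\LL$ also induces maps
\[\V^\vee\longrightarrow V^\vee(k\eta)\longrightarrow\OO((k+1)\eta-\D).\]
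Their composite is nonzero and factors through $\ell^\vee$, so $\deg\ell\geq-(k+1)\deg\Theta$. Generically $\W$ is spanned by the image of $E_0$ and a lift of $\ell$. By Lemma \ref{nef},
\[\deg\Q\leq-\deg\W\leq Cn\deg\Lambda+(k+1)\deg\Theta,\]
and the claim follows.\qed

\section{Growth of the invariants}

This section proves the estimate on which both main theorems rest.

\begin{thm}\label{growth}
Given $\epsilon>0$ and $r\geq1$ there is a constant $C$ such that
\[|\PT(d,n)|\leq C\exp\big(\epsilon(d^2+|n|)\big),\qquad|\Omega(\alpha)|\leq C\exp(\epsilon w(\alpha))\]
for all $d,n$ and all $\alpha=\alpha(r,k,m)$.
\end{thm}

\subsection{A numerical lemma}
The following inequalities will show that the factors of a term in Corollary \ref{expand} are, taken together, smaller than the class being expanded.

\begin{lemma}\label{num}
Suppose given $0<\mu_1\leq\dots\leq\mu_p<\mu_{p+1}=\infty$ and non-negative numbers $e_1,\dots,e_{p+1}$, $y_1,\dots,y_p$ and $S$, with
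\[S+\sum_{i\leq j}y_i\leq\sum_{i=1}^{p+1}e_i\min(\mu_i,\mu_j)\qquad(1\leq j\leq p).\]
Put $D=\sum e_i$. Put $a_i=y_ie_i/\mu_i$ and $b_i=Se_i/\mu_i$ for $i\leq p$, and $a_{p+1}=e_{p+1}^2$, $b_{p+1}=0$. Then $a_i+b_i\leq e_iD$ for all $i$. If $u=a_{i_0}+b_{i_0}$ is the largest of these sums, then
\begin{equation}\label{gap}u+1.1\sum_{i\neq i_0}(a_i+0.6\,b_i)\leq D^2-\tfrac1{25}(D^2-u).\end{equation}
\end{lemma}

\begin{pf}
The first claim follows from $S+y_j\leq D\mu_j$. It gives $\sum_{i\neq i_0}(a_i+b_i)\leq D^2-u$. Since $1.1\,(0.4\cdot\frac23+0.6)<\frac{24}{25}$, it remains to show that $\sum_{i\neq i_0}a_i\leq\frac23(D^2-u)$. Adding $S$ to $y_{i_0}$, or discarding it if $i_0=p+1$, we may assume $S=0$.

Set $\delta_j=\sum_{i>j}e_i$ and $\lambda_j=y_j/\mu_j$, and define
\[l_j=\delta_j+\mu_j^{-1}\sum_{i\leq j}(e_i\mu_i-y_i),\qquad m_j=\max(\delta_j,l_j),\qquad\Pi_j=\delta_jm_j,\]
with $m_0=D$. By hypothesis $l_j\geq0$, and since the $\mu_j$ increase, $l_j+\lambda_j\leq m_{j-1}$. We claim that
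\begin{equation}\label{step}a_j+\Pi_j+\tfrac12\min(a_j,\Pi_j)\leq\Pi_{j-1}.\end{equation}
If $m_j=l_j$ then $\Pi_{j-1}\geq(\delta_j+e_j)(l_j+\lambda_j)\geq\Pi_j+a_j+2\sqrt{a_j\Pi_j}$. If $m_j=\delta_j$, put $m=m_{j-1}\geq\delta_j+e_j$. Then $a_j\leq e_jm$, so $\Pi_{j-1}-a_j-\Pi_j\geq\delta_j(m-\delta_j)$. This is at least $\Pi_j$ if $2\delta_j\leq m$, and at least $a_j/2$ otherwise. This proves \eqref{step}.

Now $a_{p+1}\leq\Pi_p$, and downward induction using \eqref{step} gives
\[\tfrac32\sum_{i>j}a_i-\tfrac12\max_{i>j}a_i\leq\Pi_j.\]
The case $j=0$ is the required inequality.
\end{pf}

\subsection{Weights}
Put $\phi(z)=(1-z)/(1+z)$. For fixed $r\geq1$ the function $W\mapsto W\phi(rW^{-0.01})$ increases from $0$ to $\infty$ on $W\geq r^{100}$, with derivative at most $1$. For a class with $\hat w\geq0$ define $W(\alpha)$ to be the solution of
\[W\phi(rW^{-0.01})=\hat w.\]
For fixed $r$ we have $W(\alpha)\sim w$ as $w\to\infty$. The \emph{basic numbers} are the $\Omega(\alpha)$, of weight $W(\alpha)$, and the $\|L_d\|$, of weight $d^2$. Up to twisting, only finitely many have weight below a given bound.

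Fix $W$ and put $R=W^{0.01}$. Let $A-Br$ be any tangent line to the convex function $r\mapsto W\phi(r/R)$. For $y>0$, convexity gives
\begin{equation}\label{tangent}\hat w+y^{0.99}Br\leq yA\quad\Longrightarrow\quad W(\alpha)\leq yW.\end{equation}
The purpose of the convexity is that each $\Omega(\alpha)$ will be the unique heaviest term in some instance of Corollary \ref{expand}.

\subsection{The induction}

\begin{prop}\label{ind}
Given $0<\sigma_0\leq1$ and $E'\geq0$ there is a $W_0$ with the following property. Let $W\geq W_0$, $\sigma\geq\sigma_0$ and $E\geq0$. Suppose that every basic number $z$ of weight $W'<W$ satisfies
\[\log|z|\leq\min(\sigma W'+E,\ 1.1\,\sigma W'+E').\]
Then every basic number of weight $W$ satisfies $\log|z|\leq\sigma W+E$.
\end{prop}

\begin{pf}
Throughout, $W$ is large in terms of $M$, $\sigma_0$ and $E'$ only. Write $X=\exp(\sigma W+E)$.

\emph{Step 1: comparing $Z$ and $L$.} Proposition \ref{gw} and the multiple cover formula give $|n_{0,j}|\leq(2j)^{Cj}$. So for $j\leq\sqrt W$ the coefficients of $x^j$ in $Z^0$ and $1/Z^0$ are at most $W^{Cj}$ on the circle $|q|=1-W^{-2}$. By \eqref{factor} and Cauchy's estimate, if $d\leq\sqrt W$ and $|n|\leq W^2$ then
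\begin{equation}\label{compare}
\begin{split}|\PT(d,n)|&\leq W^{C(d+1)}\max_{j\leq d}\|L_j\|,\\ |L_{d,n}|&\leq W^{C(d+1)}\max_{j\leq d,\,m\leq n}|\PT(j,m)|.\end{split}\end{equation}

\emph{Step 2: the expansion.} Suppose $d\leq\sqrt W$, and that $s=-2\kappa n$ satisfies $W/4R\leq s\leq CW$. For $T=\sqrt W/100\kappa R$, Proposition \ref{wc}(b) gives $P_T(v(d,n))=0$. So $-\PT(d,n)$ equals the sum in Corollary \ref{expand}.

In each nonzero term $p\leq\rho_p\leq200R$, and $e_i\geq W^{0.4}$ for $i\leq p$. Put $e_{p+1}=d_p$, so that $D=\sum e_i=d+O(R^2)$. Comparing Chern characters gives
\begin{align*}
d_j&=\sum_{i>j}e_i+O(R^2),\\
-2n_j&=-2n-\sum_{i\leq j}\big(e_i\mu_i-\hat w_i/r_i\kappa\big)+O(R\sqrt W).
\end{align*}
Thus \eqref{adm} gives the hypothesis of Lemma \ref{num} with $y_i=\hat w_i/r_i\kappa$ and $S=s'/\kappa$, where $s'=s-CW^{3/4}$. (In a block of equal slopes the last inequality implies the others.) For $i\leq p$ we have
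\[a_i=\hat w_i,\qquad b_i=r_is'.\]
In particular $\hat w_i\leq D^2$. So $|n_p|\leq W^2$, and both the number of terms and their coefficients are at most $W^{CR}$.

Put $W_i=W(\alpha_i)$ and $W_{p+1}=d_p^2$. Say that a term \emph{gains} $\Gamma$ if
\[W_{i_0}+1.1\sum_{i\neq i_0}W_i\leq W-\Gamma\quad\text{and}\quad\Gamma\geq(d_p+1)W^{1/4}.\]
Apply \eqref{compare} to the last factor. Then use the first bound of the hypothesis for the factor $i_0$ and the second for the others. We find that such a term, multiplied by the total number of terms, is at most
\begin{equation}\label{term}X\exp(-0.9\,\sigma\Gamma).\end{equation}

\emph{Step 3: rank zero.} Let $\alpha_0$ have weight $W$. Put $z=r_0/R\in[1/R,1]$. The tangent line at $r_0$ has
\[A=W\Big(1-\frac{2z^2}{(1+z)^2}\Big)\in\Big[\frac W2,\,W-\frac W{2R^2}\Big],\qquad B=\frac{2W}{R(1+z)^2}\geq\frac W{2R},\]
and $\hat w_0=A-Br_0$. After twisting we may assume that $\alpha_0=\alpha(r_0,d,n)$ with $d=\sqrt A+O(R)$. Then Step 2 applies to $(d,n)$, and
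\begin{equation}\label{approx}D^2=A+O(R^2\sqrt W)\leq W,\qquad s'=B+O(W^{3/4}).\end{equation}
As $d^2\leq W-W/3R^2$, \eqref{compare} gives $|\PT(d,n)|\leq X/2$. The expansion contains the term $\pm(\chi_{r_0}-n-r_0d)\,\Omega(\alpha_0)$, whose coefficient is a nonzero integer. By \eqref{term} it is enough to show that every other nonzero term has a gain.

Suppose first that $D-e_{i_0}\geq W^{0.4}$. Then $u/D^2\leq1-W^{-0.1}$. Apply \eqref{tangent} with
\[y=(1+W^{-0.2})\,u/D^2\ \text{ for }i=i_0,\qquad y=(1+W^{-0.2})(a_i+0.6\,b_i)/D^2\ \text{ for }i\neq i_0.\]
Its hypothesis follows from \eqref{approx}, since $y\leq1$ in the first case, while in the second $a_i+b_i\leq D^2/2$ and so $y^{0.99}\leq0.6$. Hence $W_i\leq yW$, and this also holds for $i=p+1$. By \eqref{gap} the term gains $W^{0.85}$.

In the remaining terms $p=i_0=1$ and $d_1<W^{0.4}$. By Lemma \ref{num} and \eqref{approx} we have $\hat w_1\leq A-Br_1+O(RW^{3/4})$. If $r_1\neq r_0$, strict convexity gives $\hat w_1\leq W\phi(r_1/R)-W/CR^2$. So $W_1\leq W-W/CR^2$, and again the term gains $W^{0.85}$. If $r_1=r_0$, then \eqref{add} gives exactly
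\[w_1=w_0-2e_0d_1+d_1^2+2r_0\kappa(r_0d_1-n_1).\]
When $d_1=0$ we must have $n_1=0$, and this is the term containing $\Omega(\alpha_0)$. Otherwise $-n_1\leq Cd_1^2$ and $e_0\geq0.7\sqrt W$ give $w_1\leq w_0-d_1\sqrt W$. So $W_1\leq W-d_1\sqrt W$, and the term gains $d_1\sqrt W/2$.

\emph{Step 4: the extreme coefficients of $L_d$.} Return to Step 2 with $s\geq6W/R$, and use the tangent line at $r=0$, for which $A=W$ and $B=2W/R\leq0.6\,s'$. For $i\leq p$ we have $a_i+0.6\,b_i\leq D^2-0.4\,s'\leq W$. So \eqref{tangent} gives $W_i\leq a_i+0.6\,b_i$, which is also true for $i=p+1$. By \eqref{gap} and $D^2-u\geq\sum_{i\neq i_0}b_i$,
\[W_{i_0}+1.1\sum_{i\neq i_0}W_i\leq D^2-s'/25\leq W-s/30.\]
Every term therefore gains $s/30$. Now let $d^2=W$. From \eqref{compare}, \eqref{term} and the symmetry of $L_d$ we obtain
\begin{equation}\label{tail}|L_{d,n}|\leq X\exp(-\sigma|n|/20)\qquad\text{for }|n|\geq3W^{0.99}.\end{equation}

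\emph{Step 5: the other coefficients.} Suppose that $\|L_d\|>X$, and put $F(\lambda)=L_d(\exp(i\lambda))$ and $\tau=\sigma_0/40$. By \eqref{tail},
\[|F(\lambda)|\leq\|L_d\|\exp(W^{0.99})\qquad\text{for }|\operatorname{Im}\lambda|<\tau.\]
Let $G=\lceil W^{0.995}\rceil$. By Proposition \ref{gw}, the coefficient of $\lambda^jx^l$ in $\log L$ is at most $G^{C(j+l)}$ for $j,l\leq G$. The same then holds for $L$. So the first $G$ Taylor coefficients of $F$ are at most $G^{CG}$.

The map $z=\tanh(\pi\lambda/4\tau)$ takes the strip to the unit disc, and $[-\pi,\pi]$ to an interval $[-\vartheta,\vartheta]$, where $\vartheta<1$ depends only on $\sigma_0$. Write $F=\sum c_jz^j$. All the $c_j$ are at most $\|L_d\|\exp(W^{0.99})$. For $j<G$ they are also at most $G^{CG}$, by Cauchy's estimate on $|z|=\frac12$ applied to the Taylor polynomial of $F$. Hence
\[\|L_d\|\leq\sup_{[-\pi,\pi]}|F|\leq G^{CG}+\frac{\vartheta^G\exp(W^{0.99})}{1-\vartheta}\,\|L_d\|\leq G^{CG}+\tfrac12\|L_d\|.\]
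Since $2G^{CG}<\exp(\sigma_0W)\leq X$, this is a contradiction.
\end{pf}

\subsection{Proof of Theorem \ref{growth}}
Take $\sigma_0=1$ and $E=E'=0$, and choose $\sigma\geq1$ so that $\log|z|\leq\sigma W$ for all basic numbers of weight $W<W_0$. By Proposition \ref{ind} this bound holds for all weights.

Suppose next that $\log|z|\leq1.1\,\sigma W+E'$ for all basic numbers, for some $\sigma>0$. Choose $E$ to cover the finitely many weights below the corresponding $W_0$. The Proposition gives $\log|z|\leq\sigma W+E$ for all weights. Repeating this, we can make $\sigma$ as small as we like. This proves the claim for $\Omega$, and shows that $\|L_d\|\leq\exp(o(d^2))$. The claim for $\PT$ follows as in Step 1, using a fixed circle $|q|=1-\epsilon'$ with $\epsilon'$ small.\qed

\section{The $q$-Borel transform}

We now fix $0<|q|<1$ and allow constants to depend on $q$. Theorem \ref{borel}(a) is immediate from \eqref{what} and Theorem \ref{growth}. For part (b) we return to generating functions.

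\subsection{Finite volume series}
Define
\[Z_{T,d}(q)=\sum_nP_T(v(d,n))(-q)^n,\qquad Z_T=\sum_dZ_{T,d}(q)x^d,\]
where $d$ runs over the degrees in range. Iterate Proposition \ref{wc}(c), twisting each intermediate rank one class to have $c_1=0$. By \eqref{add} we obtain, in every degree which is in range for $T'$,
\begin{equation}\label{stokes}Z_T=Z_{T'}+\sum_{1\leq\rho<T'}\St^\rho_{T,T'}Z_{T'-\rho}.\end{equation}
Note that $\St^\rho_{T,T'}$ raises the degree in $x$ by at least $\rho\kappa(T'-\rho/2)$.

\begin{lemma}\label{small}
Fix $A>0$. For $T\gg0$ and $1\leq d\leq AT$ one has $|Z_{T,d}(q)|\leq|q|^{-0.6\,dT}$.
\end{lemma}

\begin{pf}
In Corollary \ref{expand} we have $\rho_p\leq2A$. With constants depending on $A$,
\[n_p+\sum w_i/2r_i\kappa=n+O(d^2),\]
and each summand on the left is at least $-Cd^2$. So all the $w_i$ and $n_p$ are $O(d^2+|n|)$, and the number of terms and their coefficients are polynomially bounded. Theorem \ref{growth} gives $|P_T(v(d,n))|\leq C\exp(\epsilon(d^2+|n|))$ for every $\epsilon>0$, with $C$ independent of $T$. Summing over the $n$ allowed by Proposition \ref{wc}(b), we obtain the bound $|q|^{-(1/2+o(1))dT}$.
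\end{pf}

\subsection{Proof of Theorem \ref{borel}(b)}
Let $d$ be large. Apply \eqref{stokes} with $T'=3d/4\kappa+1/2$ and $T\gg0$. Only $\rho=1$ contributes to degree $d$, through the operators $\Delta_{1,d-e}$ with $e<d/4$. For these $e$ we have $Z_{T'-1,e}=Z_e$. Since $\gamma(d)-\gamma(d-e)-e=de/\kappa-\gamma(e)$, we find
\begin{equation}\label{oneline}
(-1)^dq^{\gamma(d)}(Z_d-Z_{T',d})=\sum_{e<d/4}(-1)^{\chi_1+e-1}q^{de/\kappa-\gamma(e)}Z_e\,R_{d,e},
\end{equation}
where
\[R_{d,e}=\big(\gamma(d-e)+\chi_1-d-q\partial_q\big)h_{d-e}.\]
By Lemma \ref{small} we have $q^{\gamma(d)}Z_{T',d}=O(|q|^{d^2/25\kappa})$. Up to an entire function, $B(\xi)$ is therefore
\[\sum_{e\geq0}(-1)^{\chi_1+e-1}q^{-\gamma(e)}Z_e\sum_{d>4e}R_{d,e}\,(q^{e/\kappa}\xi)^d.\]

For fixed $e$, the number $R_{d,e}$ is a quasi-polynomial in $d$ of period $\kappa$, with leading term $h_{d-e}\,d^2/2\kappa$. So the inner sum is a rational function of $\xi$, with poles only where $\zeta q^{e/\kappa}\xi=1$. Its most singular term at such a point is
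\[\kappa^{-1}\zeta^{-e}\,\hat h_\zeta\,(1-\zeta q^{e/\kappa}\xi)^{-3}.\]
If $\xi$ is bounded and $e$ is large then $|q^{e/\kappa}\xi|\leq|q|^{e/2\kappa}$, and the inner sum is $O(e^2|q|^{2e^2/\kappa})$. Lemma \ref{small} with $T=e/\kappa+2$ gives $q^{-\gamma(e)}Z_e=O(|q|^{-1.2\,e^2/\kappa})$. The sum over $e$ thus converges locally uniformly, and the result follows.\qed

\section{Resummation}

It remains to prove Theorem \ref{sum}. Throughout this section $T-1\leq T'\leq T$.

\subsection{The Stokes operators}

\begin{lemma}\label{order}
If $(f_T)$ has order $a$, then $\St^\rho_{T,T'}f_{T'-\rho}$ has order $a+\rho\kappa/2$.
\end{lemma}

\begin{pf}
The operator is a sum of a bounded number of products of operators $\Delta_{r,k}$ with $k=r\kappa T+O(1)$. For these, $m=(w-k^2)/2r\kappa+O(T)$, so on the annulus \eqref{annulus}
\[|q^mx^k|\leq|q|^{r\kappa T^2/2-CT+w/2r\kappa}.\]
The sum over $m$ is controlled by Theorem \ref{growth}, and the derivative $x\partial_x$ by Cauchy's estimate on a wider annulus.
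\end{pf}

\subsection{Existence}
Choose a non-decreasing function $A(T)\to\infty$ which grows so slowly that Lemma \ref{small} holds for $d\leq A(T)T$. Put
\[f_T=\sum_{d\leq A(T)T}Z_{T,d}(q)\,x^d.\]
On \eqref{annulus} the term of degree $d\geq1$ is at most $|q|^{dT/3}$ once $T$ is large. Also $Z_{T,d}=Z_d$ for $d\leq3N$ and $T\gg0$. This proves property (a).

For (b), fix an integer $A>2(N+1)\kappa$ and consider the polynomial
\[g=f_T-f_{T'}-\sum_{\rho=1}^{2A}\St^\rho_{T,T'}f_{T'-\rho}.\]
By \eqref{stokes}, for $T\gg0$ it has no terms of degree $d\leq AT$. By the last paragraph and the proof of Lemma \ref{order}, its term of degree $d$ is at most $|q|^{dT/4-CT}$. So $g$ has order $A/4$. The family $(f_T)$ is bounded, so by Lemma \ref{order} the summands with $\rho>N$ have order $(N+1)\kappa/2$. This proves (b).

\subsection{Uniqueness}
We use an analogue of Watson's theorem on asymptotic series.

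\begin{lemma}\label{watson}
Suppose that $g_T=O(|q|^{NT})$ for every $N$, and that $g_T-g_{T'}$ has order $a>0$. Then $(g_T)$ has order $a$.
\end{lemma}

\begin{pf}
It is enough to treat integers $T=j\geq j_0$. Write $g_j=\sum_{d\in\Z}c_{j,d}x^d$, set $c_{j_0-1,d}=0$, and fix $b$. Cauchy's estimate on the circles $|x|=|q|^{i\pm(b+1)}$ gives
\[|c_{i,d}-c_{i-1,d}|\leq|q|^{ai^2-Ci-id+(b+1)|d|}\qquad(i\geq j_0).\]
The first hypothesis shows that $c_{i,d}\to0$ as $i\to\infty$. So $c_{j,d}$ is, up to sign, the sum of these differences over $i>j$, and is also their sum over $i\leq j$. Use the first expression if $d\leq2aj$ and the second otherwise. In either case
\[ai^2-id\geq aj^2-jd+a(i-j)^2\]
for all $i$ in the sum. Hence $|c_{j,d}|\leq|q|^{aj^2-Cj-jd+(b+1)|d|}$, and summing over $d$ gives the required bound on \eqref{annulus}.
\end{pf}

Let $(g_T)$ be the difference of two families as in Theorem \ref{sum}. By (a) it is $O(|q|^{NT})$ for all $N$, and in particular has order $0$. If it has order $a$, then (b) and Lemma \ref{order} show that $g_T-g_{T'}$ has order $a+\kappa/2$. By Lemma \ref{watson} so does $(g_T)$. It is therefore negligible, and the proof of Theorem \ref{sum} is complete.

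\end{document}
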